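# A multiscale Monte-Carlo scheme for convex semi-linear PDEs and BSDEs with polynomial cost, uniformly in the viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We design a Monte-Carlo scheme for viscous Hamilton–Jacobi–Bellman equations, and for the related backward stochastic differential equations (BSDEs). The running and terminal costs are convex and Lipschitz, and the Hessian of the Hamiltonian has condition number at most $\kappa$. The cost of the scheme is polynomial, of degree $O(\sqrt\kappa)$, jointly in the dimension, the inverse accuracy, the horizon and the Lipschitz constants. The diffusion matrix may be small, anisotropic or degenerate. To our knowledge, such a bound was available only when the equation reduces to convex minimization or to log-concave integration. The result extends to discrete time control problems with arbitrarily dependent noise, for which the scheme also produces nearly optimal decisions. The proof combines a Hardy inequality for adapted processes, a weighted stability estimate and a multilevel simulation across time scales.

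## 1 Introduction

Monte-Carlo methods for semi-linear parabolic equations now come with polynomial bounds in the dimension. These bounds concern a fixed horizon, a fixed viscosity and data of fixed size, and they deteriorate when the nonlinear transport dominates the diffusion. In control problems this is the usual situation, since the controller is meant to move the state further than the noise does. We show that convexity of the data removes this restriction.

**The problem.** We approximate the solution of
$$
\partial_tu+\tfrac12\mathrm{Tr}(\sigma\sigma^\top D^2u)-H(\nabla u)+V(t,x)=0,\qquad u(T,\cdot)=g,\tag{1.1}
$$
on $[0,T]\times\mathbb R^d$. Here $\sigma$ is any $d\times d$ matrix, the functions $g$ and $V(t,\cdot)$ are convex and Lipschitz, and $I\le D^2H\le\kappa I$.

We normalize $H(0)=0$ and $\nabla H(0)=0$. Any Hamiltonian with $\lambda I\le D^2H\le\kappa\lambda I$ takes this form after scaling $u$, changing to a moving frame and adding a constant to $V$. After a linear change of variables, every positive definite quadratic Hamiltonian has $\kappa=1$.

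**Feynman–Kac representations.** Let $L=H^*$ be the Legendre transform of $H$. By the solution of (1.1) we mean the value function
$$
u(t,x)=\inf_\alpha\mathbb E\Big[\int_t^T\big(L(\alpha_s)+V(s,X_s)\big)ds+g(X_T)\Big],\qquad dX_s=-\alpha_s\,ds+\sigma\,dW_s,\quad X_t=x,\tag{1.2}
$$
where $\alpha$ ranges over adapted square integrable controls. This is the viscosity solution of (1.1), see [8]. If $\sigma$ is invertible, then $u$ and $\sigma^\top\nabla u$, evaluated along $x+\sigma W$, solve the BSDE with terminal function $g$ and driver $V(t,x)-H(\sigma^{-\top}z)$.

**Applications.** We also treat the discrete time version of (1.2), with random costs and dependent noise. It includes tracking a random target with squared movement costs, and trading many assets with quadratic price impact and a convex Lipschitz risk penalty.

**Numerical approximations.** Gobet, López-Salas and Vázquez [10] analyze a parallel quasi-regression scheme for drivers that do not depend on the gradient. Their error constant comes from a Gronwall argument, and their bases grow exponentially with $d$. They also point to the small maturities and small nonlinearities required by branching methods, and to the lack of guarantees for deep learning methods.

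Multilevel Picard schemes [7, 12] have polynomial cost in $d$ and $1/\varepsilon$ for gradient-independent drivers. Beretti, Do, Fernández-Hernández, Jentzen and Kuckuck [3] recently obtained the cost $c\,d^2\varepsilon^{-7}$ for gradient-dependent drivers and unit viscosity. They need no convexity, but $c$ may depend on the horizon and on the size of the data. Without convexity, a bound that is polynomial in all the parameters is impossible (Section 4).

For convex data, two special cases are well understood.

- If $\sigma=0$, then (1.2) is a deterministic convex program. Darbon and Osher [5] exploit this through the Hopf formula.
- If $H$ is quadratic and matched to $\sigma$, the Cole–Hopf transform turns (1.1) into a log-concave integral. The Markov chain methods initiated by Dyer, Frieze and Kannan [6] compute it in polynomial time [2].

Neither reduction applies to a non-quadratic $H$ with noise, or even to $H(p)=|p|^2/2$ with anisotropic noise.

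Methods for convex multistage stochastic programs apply to wider classes than ours. Their general bounds are exponential in the number of stages [14, 19], in the state dimension [13], or in the inverse accuracy [20]. For instance, Zhang and Jaillet [20] reach accuracy $\epsilon$ per stage, over $N$ stages, with $O(N\min\{e^{C/\epsilon^2},(C/\epsilon)^{2N}\})$ gradient calls.

**Polynomial cost.** We prove that $u(0,x)$ can be computed with root mean square error $\varepsilon$ in
$$
\Big(\frac{\kappa\,G\,(T+T^{-1})(1+|\sigma|)}{\varepsilon}\Big)^{C\sqrt\kappa}
$$
vector operations and evaluations of the data. Here $G$ is the Lipschitz constant of $V$ and $g$, and $C$ is absolute (Theorem 4). Theorem 3 gives the discrete time result, with cost polynomial in the number of stages. The argument has three steps.

1. We minimize over adapted paths by proximal iterations. The metric weights the effect at date $i$ of information received at date $r$ by about $(i-r+1)^{-2}$. By Hardy's inequality, logarithmically many iterations suffice, whatever the stiffness of $V$.
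2. All these iterations together form one monotone forward-backward system. Its state is a plan for the whole future path, which is revised as information arrives. Parts of the plan at very different distances from the present interact weakly.
3. A conditional expectation concerning a date at distance $h$ can therefore be computed by simulating ahead for a time proportional to $h$. Only logarithmically many nested simulations occur, and a multilevel estimator pays a constant factor for each.

Several ingredients are borrowed. These are accelerated proximal iterations [11, 17], the monotonicity method for forward-backward systems [18], Agmon weights [1], and multilevel telescoping [7, 9]. Recursive evaluation of a decoupling field appears in [4], and recursive evaluation of a policy along the realized scenario appears in [20]. Decay of sensitivity in optimal control is studied in [15].

**Organization of the paper.** Section 2 presents the model, the algorithm and the results. The proofs are in Section 3. Section 4 discusses implementation and limitations. The Appendix treats regularization and time discretization.

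**Notations of the paper.**

(i) $|\cdot|$ is the norm of a vector, the Frobenius norm of $\sigma$, or the operator norm of another linear map.

(ii) For an array $y=(y(i))_{1\le i\le N}$, we set $\|y\|^2=\sum_i|y(i)|^2$ and $\|y\|_2^2=\mathbb E\|y\|^2$. Scalar arrays act by pointwise multiplication.

(iii) $c$ and $C$ are positive absolute constants whose values may change from line to line.

## 2 Mathematical framework and basic properties

### 2.1 Model

Let $\xi_1,\dots,\xi_N$ take values in a standard Borel space, with arbitrary dependence. Set $\mathcal F_t=\sigma(\xi_1,\dots,\xi_{t\wedge N})$. A *history* at time $t$ is a value of these variables. The conditional expectation $\mathbb E_t$ is defined for every history by fixed transition kernels, from which a simulator can sample.

The functions $H_i,V_i:\mathbb R^d\to\mathbb R$ depend measurably on the history at time $i$. For some $\kappa,G\ge1$, we assume the following for every history.

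**(A$_H$)** $H_i(0)=0$, $\nabla H_i(0)=0$, and both $H_i-\frac12|\cdot|^2$ and $\frac\kappa2|\cdot|^2-H_i$ are convex.

**(A$_V$)** $V_i$ is convex and $G$-Lipschitz. Moreover $\mathbb E|V_i(0)|^2\le G^2$.

Then $L_i=H_i^*$ is $\kappa^{-1}$-strongly convex, has a $1$-Lipschitz gradient, and attains its minimum $0$ at the origin. The problem is
$$
v^*=\inf_a\mathcal J(a),\qquad\mathcal J(a)=\mathbb E\sum_{i=1}^N\big(L_i(a_i)+V_i(x_i)\big),\qquad x_i=a_1+\dots+a_i,\tag{2.1}
$$
where each $a_i$ is square integrable and $\mathcal F_i$-measurable.

An *operation* is one of the following:

- a call to the simulator;
- an evaluation of $H_i$ or $V_i$, with a subgradient;
- an arithmetic operation, comparison or square root on scalars;
- a linear combination or inner product of two vectors of $\mathbb R^d$.

The scheme is built under an extra assumption, which Lemma A.1 removes.

**(A$_{\rm reg}$)** $\nabla V_i$ is $1$-Lipschitz. Instead of being given exactly, it can be computed to any accuracy $\tau\le1$ in $CG^2\tau^{-2}$ operations.

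Under (A$_{\rm reg}$), the gradient of the pathwise cost with respect to $x_i$ is
$$
B_i(x)=\nabla L_i(x_i-x_{i-1})-\nabla L_{i+1}(x_{i+1}-x_i)+\nabla V_i(x_i),
$$
where $x_0=0$ and the middle term is absent for $i=N$. The map $B$ is monotone and $5$-Lipschitz. The unique optimal path $x^*$ satisfies $\nabla L_i(a^*_i)=-\mathbb E_i\sum_{j\ge i}\nabla V_j(x_j^*)$, so that
$$
|a_i^*|\le\kappa NG.\tag{2.2}
$$

### 2.2 Proximal iterations and the forward-backward system

**Time scales.** Let $m\ge20$ be an integer, to be fixed as an absolute constant after Theorem 1. For integers $t\ge0$ and $1\le i\le N$, set
$$
h_t(i)=\max(i-t+m+1,\;m-2),\qquad \bar c_t=h_t^2/m^3,
$$
$$
I_{t,k}=\{i:2^km\le h_t(i)<2^{k+1}m\}\quad(k\ge0),\qquad I_{t,-1}=\{i:i=t-2\}.
$$
A *node* is a pair $(t,k)$ with $I_{t,k}\neq\emptyset$ and either $k=-1$ or $2^k\mid t$. There are at most $CN^2$ nodes. For $k\ge0$ we have
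$$
I_{t,k}\subset I_{t+2^k,k}\cup I_{t+2^k,k-1}.\tag{2.3}
$$
Define $\rho_t(i)=4^k/m^2$ if $(t,k)$ is a node with $k\ge0$, $i\in I_{t,k}$ and $i\ge t$. Otherwise set $\rho_t(i)=0$. Put $c_t=\sum_{r\ge t}\rho_r$.

As $r$ increases, $h_r(i)$ needs $2^km$ steps to cross $[2^km,2^{k+1}m)$. Exactly $m$ of these dates are multiples of $2^k$, and for $k=0$ the last one has $\rho_r(i)=0$. Hence
$$
\rho_t\le\frac{\bar c_t}m,\qquad c_t\le\frac43\bar c_t,\qquad c_t\ge\frac{\bar c_t}{32}\ \text{ where }h_t\ge2m.\tag{2.4}
$$
If $i\ge t$ and $h_t(i)<2m$, then $c_t(i)=(i-t+1)/m^2$. In all cases,
$$
c_t(i)\ge\frac{(i-t+1)^2}{32m^3}\qquad(i\ge t).\tag{2.5}
$$

**Proximal iterations.** Set
$$
(\mathcal Cy)_i=\sum_{r=0}^i\rho_r(i)\,\mathbb E_r[y_i],\qquad q=\frac1{1+128m^3\kappa},\qquad\gamma=\frac{1-\sqrt q}{1+\sqrt q}.
$$

**Proposition 1.** *Starting from $x^{-1}=x^0=0$, the equations*
$$
x^\ell=(1+\gamma)x^{\ell-1}-\gamma x^{\ell-2}-\mathcal CB(x^\ell)\tag{2.6}
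$$
*define adapted paths, and $\|x^\ell-x^*\|_2\le(2\kappa NG)^Ce^{-\ell\sqrt q/2}$.*

**One system for all the iterations.** Fix a number $P$ of iterations. Equip $\mathbb V=(\mathbb R^d)^P$ with the Hilbert norm $|y|^2=\sum_{\ell=1}^P25^{-\ell}|y^\ell|^2$. Let $B$ act on $\mathbb V^N$ separately on each of the $P$ components.

The shift $(\theta y)^\ell=y^{\ell-1}$, with $y^0=0$, has norm at most $1/5$. Thus $K=(1+\gamma)\theta-\gamma\theta^2$ has norm at most $1/2$, and $S=(I-K)^{-1}$ satisfies
$$
|S|\le2,\qquad\langle Sy,y\rangle\ge\tfrac12|y|^2.\tag{2.7}
$$
The second inequality follows from $2\langle e,e-Ke\rangle=|e-Ke|^2+|e|^2-|Ke|^2$ with $e=Sy$.

Given a history at time $t$ and a *plan* $z\in\mathbb V^N$, consider the system
$$
X(i)=z(i)-\sum_{r=t}^i\rho_r(i)\,S\,Y_r(i),\qquad Y_r=\mathbb E_r[B(X)]\quad(r\ge t).\tag{2.8}
$$
For $(t,z)=(0,0)$, this is (2.6) with $X=(x^1,\dots,x^P)$.

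**Proposition 2.** *System (2.8) has a unique square integrable solution. Write $U_t(z)=Y_t$, with the history implicit.*

(a) *Put $z_t=z$ and $z_{r+1}=z_r-\rho_rSY_r$. Then $Y_r=U_r(z_r)$ almost surely, and $U_t(z)=\mathbb E_t[Y_r]$ for $r\ge t$.*

(b) *For $i\ge t-2$, the value $U_t(z)(i)$ depends only on $(z(i'))_{i'\ge t-3}$. Moreover $U_t(z)(t-2)=B_{t-2}(z)$.*

The next estimate allows weights that vary like a large power of the distance to the present. It is uniform in $N$, $P$, $d$ and $\kappa$.

**Theorem 1 (Weighted stability).** *There are absolute constants $m_0$ and $C_0\ge1$ with the following property. Let $m\ge m_0$, and let $v>0$ satisfy*
$$
|\log v(i+1)-\log v(i)|\le11m/h_t(i).
$$
*Then, for every history and all plans $z,z'$,*
$$
\big\|v\,\bar c_t^{1/2}\,(U_t(z)-U_t(z'))\big\|\le C_0\big\|v\,\bar c_t^{-1/2}(z-z')\big\|.
$$

From now on, $m$ is a fixed integer with $m\ge\max(m_0,10^5C_0)$.

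**Proposition 3.** *Almost surely, $|x_i^\ell-x_{i-1}^\ell|\le R:=5^P(2NG)^C$ for all $i\le N$ and $\ell\le P$.*

**Truncation.** In the definition of $B$, we now replace $\nabla L_i(a)$ by
$$
\operatorname*{argmax}_{|p|\le R}\{p\cdot a-H_i(p)\}.\tag{2.9}
$$
This is the $1$-Lipschitz gradient of a convex function, and it equals $\nabla L_i(a)$ when $|a|\le R$. The proofs of Proposition 2, Theorem 1 and Lemma 1 below use only convexity and these Lipschitz bounds, so they remain valid. By Proposition 3 and uniqueness, the solution started from $(0,0)$ is unchanged. In addition,
$$
\|U_t(z)\|\le D:=\sqrt N(2R+G)\quad\text{for all }t,z.\tag{2.10}
$$

### 2.3 Multiscale algorithm and convergence results

Write $U_{t,k}$ and $Y_{t,k}$ for the restrictions of $U_t$ and $Y_t$ to $I_{t,k}$, extended by zero. For $t\le r$, define
$$
w_{t,r}=h_t^{-6m}\,(h_r/h_t)^{2m+4},
$$
$$
\mathcal N(t,r)=\{\text{nodes }(s,k):\ k\ge0,\ t\le s<r,\ r-s\le2^{k+1}m\}.
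$$
Given a plan $z$ at time $t$ and arrays $y_{s,k}$ supported on $I_{s,k}$, put
$$
\zeta_r(y)=z-\sum_{(s,k)\in\mathcal N(t,r)}\rho_sS\,y_{s,k}.
$$
A revision made at a node with $r-s>2^{k+1}m$ affects only dates before $r-3$. Proposition 2 therefore gives
$$
Y_{r,j}=U_{r,j}(\zeta_r(Y))\quad\text{for every node }(r,j)\text{ with }r\ge t.\tag{2.11}
$$
We use the recursion of Proposition 2(a) to define $Y_r$ along every history.

Fix a maximal level $n_*$. Let $\widehat B$ be obtained by computing each gradient in $B$ to accuracy $2^{-n_*}$. Then $|\widehat B_i-B_i|\le2^{-n_*}$ in $\mathbb V$. For (2.9), projected gradient ascent with step $1/\kappa$ contracts by the factor $1-1/\kappa$, so $C\kappa(n_*+\log R)$ operations suffice.

**Algorithm 1.** We define estimators $\mathsf U^n_{t,k}(z)$ of $U_{t,k}(z)$, and $\mathsf Y^n_{r,j}[t,z]$ of $Y_{r,j}$ for the system started from $(t,z)$. They take as input a history at time $t$, respectively $r$. Every call uses fresh randomness.

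*Initialization.* Both estimators are zero if $n\le0$, or if the set of dates concerned is empty. For $n\ge1$, set $\mathsf U^n_{t,-1}(z)=\widehat B_{t-2}(z)$.

*Forward step.* Along the given history, compute $y_{s,k}=\mathsf Y_{s,k}^{\,n-1-|j-k|}[t,z]$ for all $(s,k)\in\mathcal N(t,r)$. Return
$$
\mathsf Y^n_{r,j}[t,z]=\mathsf U^n_{r,j}(\zeta_r(y)).
$$

*Backward step* ($k\ge0$). Let $t'=t+2^k$. Given a continuation of the history up to $t'$, let $\mathsf Z^l$ be the restriction to $I_{t,k}$ of $\mathsf Y^l_{t',k}[t,z]+\mathsf Y^l_{t',k-1}[t,z]$. Return
$$
\mathsf U^n_{t,k}(z)=\sum_{l=1}^{n-1}\frac1{64^{\,n-l}}\sum_{b=1}^{64^{\,n-l}}\big(\mathsf Z^l-\mathsf Z^{l-1}\big)^{(l,b)}.
$$
Each pair $(l,b)$ uses an independent continuation, shared by the two terms of the difference.

*Output.* Along the observed noise, return the $P$-th component $\hat x$ of
$$
\widehat X=-\sum_{\text{nodes }(r,j),\ j\ge0}\rho_rS\,\mathsf Y^{n_*}_{r,j}[0,0].
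$$

Since $\rho_r(i)=0$ for $r>i$, the value $\hat x_i$ uses the observed noise only up to time $i$.

**Theorem 2 (Propagation of error).** *Assume (A$_H$), (A$_V$) and (A$_{\rm reg}$). For $n\le n_*$, and for all nodes, plans and input histories,*
$$
\big\|h_t^{-6m}(\mathsf U^n_{t,k}(z)-U_{t,k}(z))\big\|_2\le2D\,2^{-n},\qquad
\big\|w_{t,r}(\mathsf Y^n_{r,j}[t,z]-Y_{r,j})\big\|_2\le4D\,2^{-n}.
$$
*For $n\ge1$, each estimator generates at most $C^n$ recursive calls with positive level.*

Our main results follow. They do not require (A$_{\rm reg}$).

**Theorem 3 (Discrete time).** *Assume (A$_H$) and (A$_V$), and let $0<\varepsilon\le1/2$. With at most*
$$
(\kappa NG/\varepsilon)^{C\sqrt\kappa}
$$
*operations, a randomized algorithm computes:*

(a) *non-anticipative decisions $\hat a$, along the observed noise, with $\mathcal J(\hat a)\le v^*+\varepsilon$;*

(b) *an estimate $\hat v$ with $\mathbb E|\hat v-v^*|^2\le\varepsilon^2$.*

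**Theorem 4 (Continuous time).** *Let $H$ satisfy (A$_H$). Let $g$ and $V$ be convex in $x$ and $G$-Lipschitz in all their arguments, with $G\ge1$. Let $\sigma$ be arbitrary, and $0<\varepsilon\le1/2$. For every $x$, a randomized algorithm computes $u(0,x)$ with root mean square error $\varepsilon$ in at most*
$$
\big(\kappa G(T+T^{-1})(1+|\sigma|)/\varepsilon\big)^{C\sqrt\kappa}
$$
*operations. Moreover, $u(0,\cdot)$ is differentiable, and the same bound holds for $e\cdot\nabla u(0,x)$, for any unit vector $e$.*

In Theorem 4, simulating an increment of $\sigma W$ counts as one operation. Apart from evaluations of the data, each operation takes $O(d^2)$ scalar steps.

## 3 Proofs related to error analysis

### 3.1 Proof of Proposition 1

Let $\mathcal H$ be the space of adapted square integrable paths. Set $\Pi_r=\mathbb E_r-\mathbb E_{r-1}$, with $\mathbb E_{-1}=0$. Then $(\mathcal Cy)_i=\sum_{r\le i}c_r(i)\Pi_ry_i$. Hence $\mathcal C$ is positive and invertible on $\mathcal H$, and defines the equivalent Hilbert norm
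$$
\|x\|_*^2=\mathbb E\langle x,\mathcal C^{-1}x\rangle=\sum_{r}\sum_{i\ge r}\frac{\mathbb E|\Pi_rx_i|^2}{c_r(i)}.
$$
Put $a_i=x_i-x_{i-1}$ and $a_0=0$. Adaptedness gives $\Pi_rx_i=\sum_{j=r}^i\Pi_ra_j$. For each $r$, apply (2.5) and Hardy's inequality $\sum_n|n^{-1}\sum_{k\le n}b_k|^2\le4\sum_k|b_k|^2$. Summing over $r$, we obtain
$$
\|x\|_*^2\le128m^3\sum_{r}\sum_{j\ge r}\mathbb E|\Pi_ra_j|^2=128m^3\|a\|_2^2.\tag{3.1}
$$
As a function of the path, $\mathcal J$ is therefore $(128m^3\kappa)^{-1}$-strongly convex for $\|\cdot\|_*$. Its Moreau envelope
$$
\Phi(y)=\min_{x\in\mathcal H}\{\mathcal J(x)+\tfrac12\|x-y\|_*^2\}
$$
is $q$-strongly convex, has a $1$-Lipschitz gradient for this norm, and is minimized at $x^*$.

The point $x=y-\nabla\Phi(y)$ is the minimizer in the last display. It is characterized by $x=y-\mathcal CB(x)$. Thus (2.6) is Nesterov's constant step method for $\Phi$. Its convergence theorem [17, §2.2.1], whose proof holds in any Hilbert space, states that
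$$
\Phi(x^\ell)-\Phi(x^*)\le(1-\sqrt q)^\ell\big(\Phi(0)-\Phi(x^*)+\tfrac q2\|x^*\|_*^2\big).
$$
Consequently $\|x^\ell-x^*\|_*^2\le2q^{-1}e^{-\ell\sqrt q}\|x^*\|_*^2$. We conclude by (2.2), (3.1) and $\|x\|_2^2\le(\max_ic_0(i))\|x\|_*^2\le CN^2\|x\|_*^2$. ∎

### 3.2 Proof of Proposition 2

Fix the history at time $t$. We have $X(i)=z(i)$ for $i<t$, so the unknown is the adapted sequence $(X(i))_{i\ge t}$. On such sequences, the operator
$$
(\mathcal C_ty)(i)=\sum_{r=t}^i\rho_r(i)\mathbb E_r[y(i)]
$$
is self-adjoint, bounded and at least $m^{-2}I$. It commutes with $K$. System (2.8) is equivalent to
$$
(I-K)\,\mathcal C_t^{-1}(X-z)+\big(\mathbb E_i[B_i(X)]\big)_{i\ge t}=0.
$$
Since $|K|\le1/2$, the left side is Lipschitz and strongly monotone in $X$. A damped Picard iteration is then a contraction. This gives existence, uniqueness, and measurability in the history and the plan.

Conditionally on $\mathcal F_r$, the solution solves (2.8) from $(r,z_r)$. Uniqueness and the tower property give (a). For (b), recall that $B_i$ involves only the dates $i-1,i,i+1$, and that $X(i)=z(i)$ for $i<t$. ∎

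### 3.3 Proof of Theorem 1

In this proof, $c$ and $C$ do not depend on $m$. Let $\delta$ denote differences between the solutions started from $z$ and $z'$. Put $\varpi=v^2$ and
$$
Q_i=\sum_{r\ge t}\rho_r(i)\,\mathbb E_t|\delta Y_r(i)|^2,\qquad Q=\sum_i\varpi(i)Q_i,
$$
$$
\mathsf a=\|v\,\bar c_t^{1/2}\delta Y_t\|,\qquad\mathsf b=\|v\,\bar c_t^{-1/2}\delta z\|.
$$
We must show that $\mathsf a\le C_0\mathsf b$.

*Step 1: energy inequality.* Multiply the difference of the equations (2.8) by $\varpi(i)\delta B_i$. Condition the $r$-th term on $\mathcal F_r$ and use (2.7). This yields
$$
\mathbb E_t\sum_i\varpi(i)\langle\delta B_i,\delta X(i)\rangle\le\mathsf a\mathsf b-\tfrac12Q.\tag{3.2}
$$
Also, by Cauchy–Schwarz, (2.7) and (2.4),
$$
\mathbb E_t|\delta X(i)|^2\le2|\delta z(i)|^2+8c_t(i)Q_i\le2|\delta z(i)|^2+11\bar c_t(i)Q_i.\tag{3.3}
$$

*Step 2: weighted monotonicity.* Write $B_i=p_i-p_{i+1}+f_i$, where $p_i$ is the gradient of the control cost and $f_i=\nabla V_i(X(i))$. A $1$-Lipschitz gradient $F$ of a convex function satisfies $\langle F(x)-F(x'),x-x'\rangle\ge|F(x)-F(x')|^2$. Summation by parts and Young's inequality give, pathwise,
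$$
\begin{aligned}
\sum_i\varpi(i)\langle\delta B_i,\delta X(i)\rangle
&\ge\sum_i\varpi(i)\big(|\delta f_i|^2+|\delta p_i|^2\big)+\sum_{i<N}\big(\varpi(i+1)-\varpi(i)\big)\langle\delta p_{i+1},\delta X(i)\rangle\\
&\ge\sum_i\varpi(i)\big(|\delta f_i|^2+\tfrac12|\delta p_i|^2\big)-\sum_{i<N}\frac{(\varpi(i+1)-\varpi(i))^2}{2\varpi(i+1)}|\delta X(i)|^2.
\end{aligned}
$$
Since $h_t\ge m/2$, we have $|\log(\varpi(i+1)/\varpi(i))|\le22m/h_t(i)\le44$. Neighboring weights are therefore comparable. The coefficient in the last sum is at most $C\varpi(i)m^2/h_t(i)^2=C\varpi(i)/(m\bar c_t(i))$. Hence
$$
\sum_i\varpi(i)\langle\delta B_i,\delta X(i)\rangle\ge c\|v\,\delta B\|^2-\frac Cm\|v\,\bar c_t^{-1/2}\delta X\|^2.\tag{3.4}
$$

*Step 3: absorption.* Combining (3.2), (3.3) and (3.4), we get
$$
c\,\mathbb E_t\|v\,\delta B\|^2+\Big(\frac12-\frac{11C}m\Big)Q\le\mathsf a\mathsf b+\frac{2C}m\mathsf b^2.
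$$
Take $m\ge44C$. By Jensen's inequality, the left side is at least
$$
\sum_i\varpi(i)\big(c+\tfrac14c_t(i)\big)|\delta Y_t(i)|^2.
$$
Where $h_t\ge2m$, we have $c_t\ge\bar c_t/32$. Elsewhere $\bar c_t\le4/m\le1$. Thus $c\,\mathsf a^2\le\mathsf a\mathsf b+\mathsf b^2$ for some absolute $c$, and the result follows. ∎

### 3.4 A preliminary result and proof of Proposition 3

**Lemma 1.** *Let $(r,j)$ be a node with $r\ge t$. For every history, and for all families $y,y'$ with $y_{s,k},y'_{s,k}$ supported on $I_{s,k}$,*
$$
\big\|w_{t,r}\big(U_{r,j}(\zeta_r(y))-U_{r,j}(\zeta_r(y'))\big)\big\|
\le\frac{8C_0}m\sum_{(s,k)\in\mathcal N(t,r)}4^{-|j-k|}e^{-(r-s)/2^k}\big\|w_{t,s}(y_{s,k}-y'_{s,k})\big\|.
$$
*Moreover, for each $k$, the factors $e^{-(r-s)/2^k}$ sum to at most $2$.*

*Proof.* Set
$$
\chi=\min\Big(1,\frac{h_r}{2^jm},\frac{2^{j+1}m}{h_r}\Big)^2,\qquad v=\chi\,w_{t,r}\,\bar c_r^{-1/2}.
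$$
Then $\chi=1$ on $I_{r,j}$. The increments of $\log h_t$ and $\log h_r$ are at most $1/h_r$. Those of $\log v$ are therefore at most
$$
\frac{2+(8m+4)+(2m+3)}{h_r}\le\frac{11m}{h_r}.
$$
By Proposition 2(b), we may make the two plans equal before date $r-3$. Theorem 1 at time $r$, together with (2.4) and (2.7), bounds the left side of the lemma by
$$
\frac{2C_0}m\sum_{(s,k)\in\mathcal N(t,r)}\big\|\mathbf 1_{\{i\ge r-3\}}\,\chi\,w_{t,r}\,(h_s/h_r)^2\,(y_{s,k}-y'_{s,k})\big\|.
$$
On $I_{s,k}$ we have $2^km\le h_s<2^{k+1}m$ and $h_r\le h_s$. Hence
$$
\chi\le4\cdot4^{-|j-k|}(h_s/h_r)^2,\qquad w_{t,r}=w_{t,s}(h_r/h_s)^{2m+4}.
$$
If also $i\ge r-3$, then $h_r=h_s-(r-s)$, so that $(h_r/h_s)^{2m}\le e^{-(r-s)/2^k}$. This proves the inequality. The last assertion holds because $s<r$ runs over multiples of $2^k$. ∎

**Proof of Proposition 3.** We work with the untruncated system. First take any $t$ and $z=0$, and define $Q$ as in Section 3.3, with $v=1$ and with $Y$ in place of $\delta Y$. As in (3.2) and (3.3),
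$$
\tfrac12Q\le-\mathbb E_t\langle B(X),X\rangle,\qquad\mathbb E_t\|X\|^2\le CN^2Q.
$$
Monotonicity gives $-\langle B(X),X\rangle\le\|B(0)\|\,\|X\|$, and $\|B(0)\|\le\sqrt NG$. It follows that $(\mathbb E_t\|X\|^2)^{1/2}\le CN^{5/2}G$. Since $B$ is $5$-Lipschitz, $\|U_t(0)\|\le CN^{5/2}G$ for every history.

Now fix a history of the system started from $(0,0)$. Let $\Xi$ be the maximum of $\|w_{0,r}Y_{r,j}\|$ over all nodes. By (2.11) and Lemma 1 with $y'=0$,
$$
\Xi\le CN^{5/2}G+\frac{16C_0}m\cdot\frac53\,\Xi\le CN^{5/2}G+\frac12\Xi.
$$
We have $w_{0,r}\ge(N+m+1)^{-8m-4}\ge(2N)^{-C}$. Equation (2.8) then gives $|X(i)|\le(2NG)^C$. Finally, $|x_i^\ell|\le5^P|X(i)|$. ∎

### 3.5 Proof of Theorem 2

*Error.* For $n\le0$, both estimates follow from (2.10). We proceed by induction on $n$.

Let $l\ge1$. Suppose that the first estimate holds at level $l$, and the second at all levels below $l$. With the notation of the forward step, (2.11) gives
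$$
\mathsf Y^l_{r,j}-Y_{r,j}=\underbrace{\mathsf U^l_{r,j}(\zeta_r(y))-U_{r,j}(\zeta_r(y))}_{\alpha}+\underbrace{U_{r,j}(\zeta_r(y))-U_{r,j}(\zeta_r(Y))}_{\beta}.
$$
The call to $\mathsf U^l$ uses fresh randomness, and its error bound is uniform in the plan. Conditioning on $y$ gives
$$
\|h_r^{-6m}\alpha\|_2\le2D\,2^{-l}.\tag{3.5}
$$
By Lemma 1 and Minkowski's inequality,
$$
\|w_{t,r}\beta\|_2\le\frac{16C_0}m\sum_{k\in\mathbb Z}4^{-|j-k|}\,4D\,2^{-l+1+|j-k|}=\frac{384C_0}mD\,2^{-l}\le\frac{D\,2^{-l}}{250}.\tag{3.6}
$$
Since $w_{t,r}\le h_r^{-6m}$, the second estimate holds at level $l$.

It remains to prove the first estimate at level $n$, assuming both estimates below $n$. For $k=-1$, it follows from Proposition 2(b) and the accuracy of $\widehat B$. For $n=1$ and $k\ge0$, it follows from (2.10).

Let $n\ge2$ and $k\ge0$. On $I_{t,k}$, the ratio $h_{t'}/h_t$ lies in $[1-1/m,\,1-1/(2m)]$. On this set,
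$$
h_t^{-6m}\le e^{-3}h_{t'}^{-6m},\qquad h_t^{-6m}\le e^3w_{t,t'}.
$$
Put $e_l=\|h_t^{-6m}\mathbf 1_{I_{t,k}}(\mathsf Z^l-Y_{t'})\|_2$, where the expectation includes the continuation. Then $e_0\le D$. For $1\le l<n$, the relations (2.3), (3.5) and (3.6) give
$$
e_l\le2\Big(2e^{-3}+\frac{e^3}{250}\Big)D\,2^{-l}\le\tfrac12D\,2^{-l}.
$$
By telescoping, the mean of $\mathsf U^n_{t,k}(z)$ is that of $\mathsf Z^{n-1}$. By Proposition 2(a), its bias in the weighted norm is at most $e_{n-1}\le D2^{-n}$. Its standard deviation in that Hilbert norm is at most
$$
\sum_{l=1}^{n-1}8^{-(n-l)}(e_l+e_{l-1})\le3D\,2^{-n}\sum_{b\ge1}4^{-b}=D\,2^{-n}.
$$
This completes the induction.

*Number of calls.* Let $\mathsf c_n$ be the maximal number of calls with positive level generated by either estimator at a level at most $n$, counting the initial call. For each $k$, the set $\mathcal N(t,r)$ has at most $2m$ nodes. Each value of $|j-k|$ corresponds to at most two values of $k$. Thus
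$$
\mathsf c_n\le2+4\sum_{l=1}^{n-1}64^{\,n-l}\mathsf c_l+4m\sum_{l=1}^{n-1}\mathsf c_l.
$$
By induction, $\mathsf c_n\le(64(8m+9))^n$. ∎

### 3.6 Proof of Theorem 3

*Step 1: regular costs.* Assume (A$_{\rm reg}$). Let $0<\delta\le1/2$ and $\Theta=\kappa NG/\delta$. By Proposition 1, the choice $P=\lceil C\sqrt\kappa\log\Theta\rceil$ gives $\|x^P-x^*\|_2\le\delta/2$.

Theorem 2 and the bound $w_{0,r}\ge(2N)^{-C}$ give
$$
\|\hat x-x^P\|_2\le5^P(2N)^CD\,2^{-n_*}\le25^P\Theta^C2^{-n_*}.
$$
This is at most $\delta/2$ for some $n_*\le C\sqrt\kappa\log\Theta$.

Apart from its recursive calls, each call uses at most $(2NPG\kappa)^CC^{n_*}$ operations. This includes simulating continuations and computing $\widehat B$. We therefore obtain a non-anticipative $\hat x$ with
$$
\|\hat x-x^*\|_2\le\delta\tag{3.7}
$$
in $\Theta^{C\sqrt\kappa}$ operations.

*Step 2: decisions.* For general costs, Lemma A.1 provides a control $a^M$ with $\mathcal J(a^M)\le v^*+\varepsilon/2$ and $|a^M_i|\le\kappa NG$. Its path is obtained from the optimal path of a regular problem with $NM$ stages, where $M=\lceil NG^2/\varepsilon\rceil$.

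Apply Step 1 to that problem. Let $\hat a_i$ be the projection of $\hat x_{iM}-\hat x_{(i-1)M}$ onto the ball of radius $\kappa NG$. Then $\|\hat a-a^M\|_2\le2\delta$. On the product of these balls, the pathwise cost in (2.1) is $2\kappa N^{3/2}G$-Lipschitz. The choice $\delta=\varepsilon/(8\kappa N^{3/2}G)$ proves (a).

*Step 3: value.* Apply (a) with $\varepsilon/2$. Conditionally on the independent seeds of the algorithm, $\hat a$ is admissible. Hence $v^*\le\mathcal J(\hat a)\le v^*+\varepsilon/2$.

Its pathwise cost has second moment at most $(2\kappa NG)^C$. We can evaluate that cost to accuracy $\varepsilon/4$ by computing each $L_i(\hat a_i)$ by gradient ascent. Averaging over $(\kappa NG/\varepsilon)^C$ independent runs proves (b). ∎

### 3.7 Proof of Theorem 4

Let $\Theta=\kappa G(T+T^{-1})(1+|\sigma|)/\varepsilon$. By Lemma A.2, some $N\le\Theta^C$ with $\Delta=T/N\le1$ gives $|u(0,x)-u_N|\le\varepsilon/2$.

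In the problem defining $u_N$, put $a_i=\Delta\alpha_i$, subtract the constants $\Delta V(t_i,x)$ and $g(x)$, and multiply the objective by $\Delta$. We obtain (2.1) with
$$
H_i(p)=\Delta^2H(p/\Delta),
$$
$$
V_i(y)=\Delta^2\big[V(t_i,x+\sigma W_{t_i}-y)-V(t_i,x)\big]+\mathbf 1_{\{i=N\}}\Delta\big[g(x+\sigma W_T-y)-g(x)\big].
$$
Assumption (A$_H$) holds with the same $\kappa$, and (A$_V$) holds with the constant $2G(1+|\sigma|\sqrt T)$. Theorem 3(b), with accuracy $\varepsilon\Delta/2$, proves the assertion on $u(0,x)$.

The function $u(0,\cdot)$ is convex, since the cost in (1.2) is jointly convex in $(x,\alpha)$. Let $|e|=1$ and $0<\tau\le\min(1,T)$. Given a control $\alpha$ from $x$, use the controls $\alpha\pm\tau e\mathbf 1_{[0,\tau]}$ from $x\pm\tau^2e$. The three paths coincide after time $\tau$. Since $\nabla L$ is $1$-Lipschitz and $V$ is $G$-Lipschitz,
$$
u(0,x+\tau^2e)+u(0,x-\tau^2e)-2u(0,x)\le(1+2G)\tau^3.
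$$
Together with convexity, this proves differentiability. It also shows that the difference quotient with step $\tau^2$ approximates $e\cdot\nabla u(0,x)$ within $(1+2G)\tau$. Take $\tau=\min(T,\varepsilon/(6G))$, and compute the two values to accuracy $\varepsilon\tau^2/4$. ∎

## 4 Implementation and limitations

The scheme uses no basis functions, no linear systems and no mixing estimate. The samples in each backward step are independent tasks, which can be run in parallel.

For $H(p)=|p|^2/2$, $\sigma=I$, $V=0$ and $T=1$, we have $u(0,0)=-\log\mathbb E\,e^{-g(W_1)}$. Theorem 4 therefore contains polynomial time integration of such log-concave functions. That consequence is known [2, 6], but the proof here does not use isoperimetry.

Convexity of the data cannot be dropped, by a standard hiding argument [16]. Take $H(p)=|p|^2/2$, $V=0$, $T=1$ and $|\sigma|\le1/8$. Compare $g=0$ with $g(y)=-4(\frac12-|y-e|)_+$, where $e$ is a uniform random unit vector. The value $u(0,0)$ is $0$ in the first case. In the second case it is at most $-1$, as the constant control $-e$ shows. A fixed query meets the support of $g$ with probability at most $e^{-cd}$, so exponentially many queries are needed.

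Our results are complexity bounds. The constant $C$ given by the proof is very large, and we report no numerical experiments. We have not shown that the degree $\sqrt\kappa$ is optimal. Constraints on the control, and control of the diffusion coefficient, are not covered.

## Appendix A. Technical estimates on regularization and time discretization

**Lemma A.1.** *Assume (A$_H$) and (A$_V$), and let $M=\lceil NG^2/\varepsilon\rceil$ with $\varepsilon\le1/2$. There is a problem with $NM$ stages satisfying (A$_H$), (A$_V$) and (A$_{\rm reg}$), with the same $\kappa$ and $G$, whose optimal path $x^*$ has the following property. The control $a_i^M=x^*_{iM}-x^*_{(i-1)M}$ is admissible for (2.1), and*
$$
|a_i^M|\le\kappa NG,\qquad\mathcal J(a^M)\le v^*+\varepsilon/2.
$$

*Proof.* Let $V_i^M(x)=\min_y\{V_i(y)+\frac M2|x-y|^2\}$. This function is convex and $G$-Lipschitz, with an $M$-Lipschitz gradient, and
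$$
V_i-G^2/(2M)\le V_i^M\le V_i.
$$
Let $a^M$ minimize (2.1) with $V_i^M$ in place of $V_i$. Then $\mathcal J(a^M)\le v^*+\varepsilon/2$. The optimality condition leading to (2.2) gives $|a_i^M|\le\kappa NG$.

Split stage $i$ into $M$ substages, and reveal $\xi_i$ at the first of them. Charge $M^{-2}L_i(Mb)$ for each move $b$. The corresponding Hamiltonian $M^{-2}H_i(Mp)$ satisfies (A$_H$). Charge the state cost $V_i^M/M$ at the last substage only. By strict convexity, the optimal moves within a stage are equal. The objective then becomes $1/M$ times the regularized one, so the optimal moves are $a_i^M/M$.

It remains to compute $y^*=\nabla V_i^M(x)/M$, which satisfies $y^*\in\partial(V_i/M)(x-y^*)$. Starting from $y_0=0$, iterate
$$
y_{k+1}=y_k+\frac{f_k-y_k}{k+1},\qquad f_k\in\partial(V_i/M)(x-y_k).
$$
All these vectors have norm at most $G$. Monotonicity gives $\langle y_k-f_k,y_k-y^*\rangle\ge|y_k-y^*|^2$. Hence, for $k\ge1$,
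$$
|y_{k+1}-y^*|^2\le\frac{k-1}{k+1}|y_k-y^*|^2+\frac{4G^2}{(k+1)^2}.
$$
By induction, $|y_k-y^*|^2\le4G^2/k$, which proves (A$_{\rm reg}$). ∎

**Lemma A.2.** *Under the assumptions of Theorem 4, let $\Delta=T/N\le1$ and $t_i=i\Delta$. Define*
$$
u_N=\inf\mathbb E\Big[\sum_{i=1}^N\Delta\big(L(\alpha_i)+V(t_i,\bar X_i)\big)+g(\bar X_N)\Big],\qquad\bar X_i=x+\sigma W_{t_i}-\Delta\sum_{j\le i}\alpha_j,
$$
*where $\alpha_i$ is a function of $W_{t_1},\dots,W_{t_i}$. With $\Lambda=2\kappa G(1+T)\sqrt T$, we have*
$$
|u(0,x)-u_N|\le CG(1+T)(1+\Lambda+|\sigma|)\sqrt\Delta.
$$

*Proof.* In both problems, we may restrict to controls that do at least as well as zero. Since $L(\alpha)\ge|\alpha|^2/(2\kappa)$, such a control satisfies
$$
\frac1{2\kappa}\mathbb E\int_0^T|\alpha_s|^2ds\le G(1+T)\,\mathbb E\int_0^T|\alpha_s|\,ds.
$$
Thus $\mathbb E\int_0^T|\alpha_s|^2ds\le\Lambda^2$. The same bound holds for $\mathbb E\sum_i\Delta|\alpha_i|^2$ in discrete time.

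Given a continuous time control, let $\alpha_i$ be its average over $(t_{i-1},t_i]$. This is admissible conditionally on the Brownian bridges between grid times, which are independent of the grid values. By Jensen's inequality, the control cost does not increase.

Conversely, given a discrete control, apply $0$ on $[0,t_1]$ and $\alpha_i$ on $(t_i,t_{i+1}]$ for $1\le i<N$. This control is adapted. Again the control cost does not increase, because $L\ge0=L(0)$.

In both constructions,
$$
\mathbb E|X_s-\bar X_i|\le C(\Lambda+|\sigma|)\sqrt\Delta\qquad\text{for }s\in[t_{i-1},t_i].
$$
The Lipschitz bounds on $V$ and $g$ give the result. ∎
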